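# Closed orbits and mixing on nilpotent covers of Anosov flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the asymptotic law $Ce^{hT}/T^{1+d/2}$, conjectured by Katsuda, for closed orbits of an Anosov flow with prescribed central holonomy in a nilpotent group of growth degree $d$. We deduce a prime geodesic theorem for every normal cover of polynomial growth of a closed negatively curved manifold. We also prove local mixing on nilpotent covers and on flat nilpotent bundles with dense holonomy. The method is the one Breuillard used for dense subgroups: lift to a lattice in a larger nilpotent group, then descend by counting lattice points along the kernel.

## 1. Introduction

Let $\varphi_t$ be a smooth transitive Anosov flow on a closed connected manifold $M$, with generator $\mathcal X$ and entropy $h$. Let $\Phi:\pi_1(M)\to\Gamma$ be a surjection onto a finitely generated nilpotent group, and let $\widehat M$ be the corresponding cover. In terms of the lower central series, the growth degree of $\Gamma$ is
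$$d=d(\Gamma)=\sum_j j\operatorname{rank}(\Gamma_j/\Gamma_{j+1}).$$
For a simply connected nilpotent Lie group $G$, define $d(G)$ in the same way using dimensions.

A closed orbit $\gamma$ has a period $\ell(\gamma)$ and a holonomy $\Phi(\gamma)$, defined up to conjugacy. For central $\alpha\in\Gamma$, put
$$\pi(T,\alpha)=\#\{\gamma\text{ prime}:\ \ell(\gamma)\le T,\ \Phi(\gamma)=\alpha\}.$$
Call an invariant probability measure $\mu$ *centred* if $\int\omega(\mathcal X)\,d\mu=0$ for every closed 1-form $\omega$ whose class lies in $\Phi^*\operatorname{Hom}(\Gamma,\mathbb R)$.

### Previous results

For abelian $\Gamma$, the asymptotics for geodesic flows are due to Phillips–Sarnak, Katsuda–Sunada, Lalley and Pollicott; see [DS, §2] for the history. Katsuda and Sunada [KS] proved that
$$\pi(T,\alpha)\sim C\,\frac{e^{hT}}{T^{1+d/2}}\tag{1}$$
when $\Gamma$ is abelian, the flow is weakly mixing, and the measure of maximal entropy is centred. Sharp [Sh] treated the non-centred case. For local mixing on abelian covers, see Oh–Pan [OP] and Dolgopyat–Nándori–Pène [DNP].

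For nilpotent $\Gamma$, Katsuda [K1] obtained (1) on compact surfaces of constant negative curvature by spectral methods. He conjectured (1) for all torsion-free nilpotent $\Gamma$ and all weakly mixing Anosov flows whose measure of maximal entropy is centred. The recent paper [K2] also leaves variable curvature and Anosov flows open. For general Anosov flows with transitive lift, Dougall and Sharp [DS] determined the exponential growth rate on amenable covers.

### New results

We use the following non-arithmeticity condition.

**(N)** There is no pair of a real $t\neq0$ and a character $\chi:\Gamma\to S^1$ with $e^{it\ell(\gamma)}=\chi(\Phi(\gamma))$ for all closed orbits $\gamma$.

This condition involves only $\Gamma^{ab}$. It is necessary for (1): if it fails, the periods counted by $\pi(T,\alpha)$ lie in an arithmetic progression.

In the next two theorems, assume (N). Let $F:M\to\mathbb R$ be Hölder, with pressure $P$, and assume that its equilibrium state $\mu$ is centred.

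**Theorem 1.** *There is $c>0$ such that, for every central $\alpha\in\Gamma$ and every $w\in C_c(\mathbb R)$,*
$$\lim_{T\to\infty}T^{1+d/2}\sum_{\gamma\text{ prime},\ \Phi(\gamma)=\alpha}e^{\int_\gamma(F-P)}\,w(\ell(\gamma)-T)=c\int w .$$
*If $P>0$, then*
$$\sum_{\gamma\text{ prime},\ \Phi(\gamma)=\alpha,\ \ell(\gamma)\le T}e^{\int_\gamma F}\sim\frac cP\,\frac{e^{PT}}{T^{1+d/2}} .$$

For the second theorem, let $\iota:\Gamma\to G$ be either the identity of $\Gamma$, or a homomorphism with dense image in a simply connected nilpotent Lie group. The flow lifts to the flat bundle $M_G=G\times_\Gamma\widehat M$. It preserves the measure $\hat\mu$ that is locally Haar measure times $\mu$. For $G=\Gamma$ we use counting measure, and $M_G=\widehat M$.

**Theorem 2.** *There is $c_G>0$ such that, for all $\Psi_1,\Psi_2\in C_c(M_G)$,*
$$\lim_{T\to\infty}T^{d(G)/2}\int\Psi_1\cdot(\Psi_2\circ\varphi_T)\,d\hat\mu=c_G\int\Psi_1\,d\hat\mu\int\Psi_2\,d\hat\mu .$$
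*The constant in Theorem 1 is $c=c_\Gamma$.*

**Corollary 3.**

(a) *If the flow is weakly mixing and its measure of maximal entropy is centred, then (1) holds for every central $\alpha$, with $C>0$ independent of $\alpha$.*

(b) *Let $V$ be a closed negatively curved manifold. Let $\widehat V\to V$ be a connected normal cover whose deck group has polynomial growth of degree $d$. The number of oriented prime closed geodesics on $V$ of length at most $T$ with trivial holonomy is asymptotic to $Ce^{hT}/T^{1+d/2}$, with $C>0$. If the deck group is nilpotent, Theorems 1 and 2 apply to the Bowen–Margulis and Liouville measures.*

(c) *Suppose (N) holds and every element of $\Gamma^{ab}$ is represented by a closed orbit. Then $\pi(T,\alpha)\sim C_\alpha e^{h_*T}/T^{1+d/2}$ for central $\alpha$, where $C_\alpha>0$ and $h_*$ is the largest entropy of a centred measure.*

Part (a) is the asymptotic law conjectured in [K1]. Katsuda also proposes an expression for $C$ as a spectral zeta value of a hypoelliptic operator. We obtain the constant as a hypoelliptic heat kernel integral, formula (13), and do not address the zeta expression.

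### Method

Breuillard [Br1] studies a dense subgroup of a nilpotent Lie group by viewing it as a lattice in a larger nilpotent group. He applies Alexopoulos's local limit theorem there, and descends by counting lattice points along the kernel.

We follow this scheme, lifting the holonomy to a free nilpotent lattice (§2) and descending in §5. The local limit theorems of [Al] and [BB] require independent increments, so §§3–4 prove one for the dependent increments of the flow, jointly with the flow time. The use of norm bounds in representations with a central character has a precedent in [Br2].

## 2. Coding and lifting

### Symbolic dynamics

We use the following standard facts; see [Bo], [BR], [PP], and [DS, §§6–7] for covers. There is a finite strongly connected directed graph, with edge set $E$, two-sided edge shift $\Sigma^\pm$ and one-sided edge shift $(\Sigma,\sigma)$. There is also a Hölder roof $r>0$ and a continuous factor map $\Pi$ from the suspension of $\Sigma^\pm$ onto $M$. They have these properties.

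* The map $\Pi$ is bounded-to-one, and one-to-one over a residual set. It is one-to-one over every closed orbit outside a proper closed invariant set $M_0$.
* The map $\Pi$ is a measure isomorphism from $\nu\times dt/\nu(r)$ to $\mu$, where $\nu$ is the Gibbs measure of a Hölder function $f$. After adding coboundaries, $r$ and $f$ are functions on $\Sigma$, and $\sum_{\sigma y=x}e^{f(y)}=1$.
* There is $\psi:E\to\Gamma$ such that $\Pi$ lifts to an equivariant factor map from the suspension of $(x,g)\mapsto(\sigma x,g\psi(x_0))$ onto $\widehat M$.

Write $r_n,f_n$ for Birkhoff sums and $\psi_n(x)=\psi(x_0)\cdots\psi(x_{n-1})$. If $\sigma^nx=x$ codes $\gamma$, then $r_n(x)=\ell(\gamma)$, $f_n(x)=\int_\gamma(F-P)$, and $\psi_n(x)$ represents $\Phi(\gamma)$. By Livšic's theorem, centring gives
$$\int\eta(\psi(x_0))\,d\nu(x)=0\qquad\text{for all }\eta\in\operatorname{Hom}(\Gamma,\mathbb R).\tag{2}$$

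**Lemma 4.** *If $t\in\mathbb R$ and a character $\chi$ satisfy $e^{itr_n(x)}=\chi(\psi_n(x))$ whenever $\sigma^nx=x$, then $t=0$ and $\chi=1$.*

*Proof.* Since $\Pi$ is bounded-to-one, there is $j\ge1$ such that the $j$-th iterate of every closed orbit is coded by a periodic point. Applying (N) to $(jt,\chi^j)$ gives $t=0$.

If $\chi\ne1$, the periodic holonomies generate a proper subgroup of $\Gamma^{ab}$. They are therefore killed by a surjection $\Gamma\to\mathbb Z/p$ with $p$ prime. The corresponding extension of $\Sigma^\pm$ splits into $p$ invariant copies of $\Sigma^\pm$. Their suspensions map to closed invariant sets covering a connected $p$-fold cover $M'$ of $M$.

The flow on $M'$ is Anosov with dense closed orbits, hence transitive. So one of these sets is all of $M'$. But that set contains only one of the $p$ points above a uniquely coded point of $M$, a contradiction. ∎

### The lift

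Choose a surjection $\rho:\Lambda\to\Gamma$ from a free nilpotent group of rank $q\ge2$ and step $s\ge1$. Let $K$ be its kernel. The group $\Lambda$ is a lattice in the free nilpotent Lie group $N$. Give it covolume one, and put $D=d(N)$.

The group $\mathbf N=N\times\mathbb R$ is graded, with $\mathbb R$ in degree one. Its dilations $\delta_t$ are automorphisms, and its homogeneous dimension is $Q=D+1$. In graded exponential coordinates $g_i$ of degrees $d_i$, put $|g|=\max_i|g_i|^{1/d_i}$. Then $|gg'|\le C(|g|+|g'|)$.

For each edge $a$, choose $\lambda_a\in\Lambda$ with $\rho(\lambda_a)=\psi(a)^{-1}$. By (2), the vector $\sum_a\nu[a]\lambda_a^{ab}\in\mathbb R^q$ lies in the real span of the image of $K$. The real span of a subgroup of $\mathbb Z^q$ equals its convex hull, and $K$ is finitely generated. Hence there is a finitely supported probability measure $\mu_K$ on $K$ such that:

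* its support contains $e$ and generates $K$;
* its mean in $\mathbb R^q$ is $-\sum_a\nu[a]\lambda_a^{ab}$.

Define a Markov chain $(X_n,S_n,T_n)$ on $\Sigma\times\Lambda\times\mathbb R$, started at $(x,e,0)$, with two kinds of moves:
$$\begin{aligned}(x,\lambda,t)&\to(ax,\ \lambda\lambda_a,\ t+r(ax))&&\text{with probability }\tfrac12e^{f(ax)},\\ (x,\lambda,t)&\to(x,\ \lambda\lambda',\ t)&&\text{with probability }\tfrac12\mu_K(\lambda').\end{aligned}$$
Here $a$ ranges over the edges ending at the initial vertex $o(x)$ of $x$. We call $a$ or $\lambda'$ the *letter* of the move.

Put
$$\bar r=\nu(r)/2,\qquad R_n=T_n-n\bar r,\qquad Y_n=(S_n,R_n)\in\mathbf N.$$
The measure $\nu$ is stationary for $X_n$. Under it, the degree-one part of $\log Y_1$ has mean zero.

## 3. Basic estimates

For $x,x'$ with $o(x)=o(x')$, let $\operatorname{dist}(x,x')=\theta^j$, where $j$ is the length of their common initial segment. Lipschitz constants refer only to such pairs. Choose $\theta<1$ so that $f$ and $r$ are Lipschitz, and put $\vartheta=(1+\theta)/2$.

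For a word $\omega$ of letters allowed from $x$, write $p_x(\omega)$ for its probability, $\omega x$ for the final state, and $(S(\omega),R(\omega,x))$ for the increment of $Y$. Summing geometric series gives
$$\Big|\log\frac{p_x(\omega)}{p_{x'}(\omega)}\Big|+|R(\omega,x)-R(\omega,x')|\le C\operatorname{dist}(x,x').\tag{3}$$
Each edge letter contracts distances by $\theta$. A random word of length $n$ therefore contracts them by $\vartheta^n$ on average.

Let $U$ be a unitary representation of $\Lambda\times\mathbb R$ on a Hilbert space $\mathcal H$, with $\|U(e,\tau)-I\|\le L|\tau|$. For Lipschitz $v:\Sigma\to\mathcal H$, set
$$\mathsf P_Uv(x)=\mathbb E_x[U(Y_1)v(X_1)].$$
Then $\mathsf P_U^nv(x)=\mathbb E_x[U(Y_n)v(X_n)]$, and (3) yields
$$\|\mathsf P_U^nv\|_\infty\le\|v\|_\infty,\qquad\operatorname{Lip}(\mathsf P_U^nv)\le C_0\|v\|_\infty+\vartheta^n\operatorname{Lip}(v).\tag{4}$$
The constant $C_0\ge1$ depends on $U$ only through $L$. We use the norm
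$$\|v\|=\max\{\|v\|_\infty,\ \operatorname{Lip}(v)/(4C_0)\}.$$

For trivial $U$, the operator $\mathsf P$ is the average of the identity and the Ruelle operator of $f$. By the Ruelle–Perron–Frobenius theorem, $\mathsf P^nu\to\nu(u)$ exponentially fast in Lipschitz norm. For $\beta\in(\mathbb R/2\pi\mathbb Z)^q\times\mathbb R$, write $\mathsf P_\beta$ for the operator of the character $y\mapsto e^{i\beta\cdot y^{ab}}$.

**Lemma 5.** *For $\beta\ne0$, the spectral radius of $\mathsf P_\beta$ is less than one.*

*Proof.* Otherwise (4) and the Ionescu-Tulcea–Marinescu theorem [HH] give a nonzero Lipschitz $u$ with $\mathsf P_\beta u=zu$ and $|z|=1$. Since $|u|\le\mathsf P|u|$ and $\nu$ is stationary with full support, $|u|$ is $\mathsf P$-invariant, hence constant. It follows that
$$e^{i\beta\cdot Y_1^{ab}}u(X_1)=zu(x)$$
for every allowed move.

Write $\beta=(\beta',t)$. The letter $e$ gives $z=e^{-it\bar r}$. The other letters from $K$ show that $\beta'$ defines a character $\chi$ of $\Gamma$. The edge letters give $e^{itr(y)}u(y)=\chi(\psi(y_0))u(\sigma y)$. Lemma 4 now gives $\beta=0$. ∎

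**Lemma 6.** *For every $j\ge1$ we have $\sup_x\mathbb E_x|Y_n|^j\le C_jn^{j/2}$. Uniformly in $x$, the variables $\delta_{1/\sqrt n}Y_n$ converge in law to $W_1$, where $W_t$ is the diffusion from $e$ with a left-invariant generator*
$$\mathcal L=\tfrac12\sum\mathsf C_{ij}V_iV_j+V_0 .$$
*Here the $V_i$ form a basis of the first layer, $V_0$ lies in the second layer, and $\mathsf C$ is positive definite.*

*Proof.* We use the classical perturbed test function method. Let $y_1,y_2$ be the parts of $\log Y_1$ of degrees one and two, viewed as left-invariant vector fields. By centring and the spectral gap, there is a Lipschitz function $b_1$, with values in the first layer, such that
$$b_1(x)-\mathsf Pb_1(x)=\mathbb E_xy_1.$$
Define the differential operators
$$\mathcal D(x)=\mathbb E_x\big[y_2+\tfrac12y_1^2+y_1b_1(X_1)\big],\qquad\mathcal L=\int\mathcal D\,d\nu.$$
They lie in a finite-dimensional space, so we can also solve $b_2-\mathsf Pb_2=\mathcal D-\mathcal L$.

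Separating symmetric and antisymmetric parts shows that $\mathcal L$ has the stated form, where $\mathsf C$ is the stationary covariance of $y_1+b_1(X_1)-b_1(X_0)$. If $\mathsf C(\beta,\beta)=0$, then $e^{i\varepsilon\beta\cdot b_1}$ is fixed by $\mathsf P_{\varepsilon\beta}$ for every $\varepsilon$. Lemma 5 forces $\beta=0$.

The coordinates of $W_t$ are linear combinations of iterated stochastic integrals, so they have all moments. Hence $e^{t\mathcal L}$ preserves the Schwartz space of $\mathbf N$, with uniform bounds for $t\le1$. For a Schwartz function $\Psi$, put
$$\Psi^\varepsilon(x,g)=\big(\Psi+\varepsilon b_1(x)\Psi+\varepsilon^2b_2(x)\Psi\big)(g).$$
Taylor's formula gives
$$\mathbb E_x\Psi^\varepsilon(X_1,g\,\delta_\varepsilon Y_1)=\Psi^\varepsilon(x,g)+\varepsilon^2\mathcal L\Psi(g)+O(\varepsilon^3)=(e^{\varepsilon^2\mathcal L}\Psi)^\varepsilon(x,g)+O(\varepsilon^3).$$
The errors are uniform in $x$, in $g$, and over bounded sets of Schwartz functions. Iterating $n=\varepsilon^{-2}$ times proves the convergence in law.

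For the moments, we may take $j$ divisible by $2\cdot s!$. Let $\Psi(g)=\sum_ig_i^{j/d_i}\asymp|g|^j$ and $\widetilde\Psi(x,g)=(\Psi+b_1(x)\Psi)(g)$. A left-invariant field of degree $i$ lowers weighted degree by $i$. The terms of degree $j-1$ cancel by the choice of $b_1$, so
$$|\mathbb E_x\widetilde\Psi(X_1,gY_1)-\widetilde\Psi(x,g)|\le C(1+|g|)^{j-2}.$$
Thus $B_n=1+\max_{i\le n}\mathbb E_x|Y_i|^j$ satisfies $B_n\le CB_n^{1-1/j}+CnB_n^{1-2/j}$. Therefore $B_n\le Cn^{j/2}$. ∎

## 4. The local limit theorem on the lattice

**Theorem 7.** *The law of $W_1$ has a continuous, positive, rapidly decaying density $p$. Uniformly in $x\in\Sigma$ and $y=(\lambda,\tau)\in\Lambda\times\mathbb R$,*
$$\mathbb P_x(S_n=\lambda,\ R_n\in[\tau,\tau+1])\le C_j\,n^{-Q/2}(1+|y|/\sqrt n)^{-j}\qquad(j\ge0),\tag{5}$$
*and, for $u\in C(\Sigma)$ and $w\in C_c(\mathbb R)$,*
$$n^{Q/2}\,\mathbb E_x\big[u(X_n)1_{S_n=\lambda}\,w(R_n-\tau)\big]=\nu(u)\Big(\int w\Big)\,p(\delta_{1/\sqrt n}y)+o(1).\tag{6}$$

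Let $\mathcal W$ be the space of Schwartz functions on $\mathbb R$ with compactly supported Fourier transform. Every $w\in C_c(\mathbb R)$ is a limit of elements of $\mathcal W$ in the norm $\sum_{i\in\mathbb Z}\sup_{[i,i+1]}|w|$. Given (5), it therefore suffices to prove (6) for Lipschitz $u$ and $w\in\mathcal W$.

We prove this version by induction on $s$. This is legitimate because the conclusions of §3 also hold for the image of the chain in each free nilpotent quotient $\Lambda/\Lambda_{i+1}$.

### 4.1. A conditional upper bound

For an interval $J\subset\{1,\dots,n\}$, let $\mathcal F_J$ be generated by the letters outside $J$ and the vertex $o(X_{\max J})$.

**Lemma 8.** *Suppose (5) holds with $j=0$. Then*
$$\mathbb P_x(S_n=\lambda,\ R_n\in[\tau,\tau+1]\mid\mathcal F_J)\le C|J|^{-Q/2},\tag{7}$$
*and (5) holds for every $j$.*

*Proof.* We may assume that $|J|$ exceeds the number of vertices. By strong connectivity and the presence of the letter $e$, every vertex is then reached in exactly $|J|$ steps, from every state, with probability bounded below.

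Let $x'$ be the state just before $J$. By (3), the probability of the word after $J$ varies by a bounded factor among blocks ending at the given vertex. So the conditional probability that the block on $J$ equals $\omega$ is at most $Cp_{x'}(\omega)$. Given $\mathcal F_J$, the event in (7) determines $S(\omega)$. By (3), it also confines $R(\omega,x')$ to an interval of bounded length. This proves (7).

For (5), we may assume that $n\ge2$ and that $|y|$ is large. On the event in (5), the increment of $Y$ over one of the two halves of $\{1,\dots,n\}$ has size at least $|y|/C$. Each increment is determined, up to $O(1)$ in the real coordinate, by the letters of its own half.

The event is therefore covered by two events, each depending on the letters of one half. By Lemma 6, each has probability $O((\sqrt n/|y|)^j)$. Apply (7) with $J$ equal to the other half. ∎

### 4.2. The case $s=1$

This is the Nagaev–Guivarc'h argument [GH, HH]. With $\beta=(\beta',t)$, the expectation in (6) equals
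$$(2\pi)^{-q-1}\int\hat w(t)\,e^{-i\beta\cdot y}\,\mathsf P^n_\beta u(x)\,d\beta .$$
The integrand has compact support. Outside any neighbourhood of $0$, it is uniformly exponentially small by Lemma 5. Near $0$, analytic perturbation theory gives, up to an exponentially small error,
$$\mathsf P_\beta^nu=\big(1-\tfrac12\mathsf C(\beta,\beta)+O(|\beta|^3)\big)^n\big(\nu(u)+O(|\beta|)\big).$$
Rescaling $\beta$ by $\sqrt n$ proves (6), with $p$ Gaussian. Taking $u=1$ and $w\in\mathcal W$ with $w\ge1_{[0,1]}$ gives (5) with $j=0$. Lemma 8 gives the rest of (5).

We record a consequence, valid for any $s$. For each cylinder $\mathcal C\subset\Sigma$ there is $c_0>0$ such that, for all large $m$ and all $x$,
$$\mathbb P_x(X_m\in\mathcal C,\ S_m^{ab}=a)\ge c_0m^{-q/2}\qquad(a\in\mathbb Z^q,\ |a|_\infty\le2\sqrt m).\tag{8}$$
To see this, take $u=1_{\mathcal C}$ and $w\ge0$ in the abelian case of (6), and integrate over $|\tau|\le\sqrt m$.

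### 4.3. Contraction from a central character

Now let $s\ge2$. Identify the central subgroup $Z=\Lambda_s$ with $\mathbb Z^\kappa$. Let $z(g)\in\mathbb R^\kappa$ be the degree-$s$ part of $\log g$, so that $z(g\zeta)=z(g)+\zeta$ for $\zeta\in Z$.

A bar on a group or a group element denotes its image modulo the top layer. The quotient has homogeneous dimension $\bar Q=Q-s\kappa$. By induction, Theorem 7 and (7) hold for $\bar Y_n$, with a density $\bar p$.

**Lemma 9.** *Let $U$ be as in §3, with $U(\zeta)=e^{i\xi\cdot\zeta}I$ for $\zeta\in Z$, where $\xi\in[-\pi,\pi]^\kappa$. Then*
$$\|\mathsf P_U^n\|\le C\exp(-c\,n|\xi|^{2/s}),$$
*with $C,c>0$ depending on $U$ only through $L$.*

*Proof.* Put $\varepsilon=4^{-s-2}$. Fix a cylinder $\mathcal C$ of diameter at most $\varepsilon/(4C_0)$ and a point $x_*\in\mathcal C$. With $c_0$ from (8), put $\eta_0=\min\{1/2,\,c_0\varepsilon^2/4\}$. Let $m$ be large enough that (8) holds and $\vartheta^m\le1/4$.

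Suppose that $\|v\|\le1$ and that $v_0=\mathsf P_U^mv(x)$ satisfies $|v_0|^2\ge1-\eta_0$ for some $x$. We claim that $|\xi|\le C_1m^{-s/2}$.

The random vector $U(Y_m)v(X_m)$ has norm at most one and mean $v_0$. It is therefore within $\varepsilon$ of $v_0$ with probability at least $1-\eta_0/\varepsilon^2$. Call $a\in\mathbb Z^q$ *good* if this happens on some path with $X_m\in\mathcal C$ and $S_m^{ab}=a$. By (8), at most $m^{q/2}/4$ points with $|a|_\infty\le2\sqrt m$ are not good.

The box $|a|_\infty\le\sqrt m$ has at least $m^{q/2}$ lattice points. So for every $b\in\mathbb Z^q$ with $|b|_\infty\le\sqrt m$, there is $a$ such that both $a+b$ and $a$ are good. The corresponding path increments $y,y'$ satisfy
$$|U(y)v(x_*)-v_0|\le2\varepsilon,\qquad|U(y')v(x_*)-v_0|\le2\varepsilon .$$
Thus $g_b=yy'^{-1}$ has image $b$ in $\Lambda^{ab}$, and $|U(g_b)v_0-v_0|\le4\varepsilon$.

An $s$-fold commutator in $\Lambda\times\mathbb R$ lies in $Z\times\{0\}$. It depends multilinearly on the images of its entries in $\Lambda^{ab}$, and it is a word of length at most $4^s$ in those entries.

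Let $\zeta$ be an $s$-fold commutator of free generators $e_{i_1},\dots,e_{i_s}$, and let $1\le n_1,\dots,n_s\le\sqrt m$. Taking the commutator of the elements $g_b$ with $b=n_1e_{i_1},\dots,n_se_{i_s}$ gives
$$|e^{in_1\cdots n_s\,\xi\cdot\zeta}-1|\le4^{s+1}\varepsilon/|v_0|\le\tfrac12 .$$

Let $\beta\in(-\pi,\pi]$ represent $\xi\cdot\zeta$ modulo $2\pi$. Every $n_1\cdots n_s\beta$ is then within $\pi/3$ of $2\pi\mathbb Z$. Increase the $n_i$ one unit at a time, starting from $(1,\dots,1)$. Their product at most doubles at each step, so by induction $|n_1\cdots n_s\beta|\le\pi/3$. Hence $|\beta|\le Cm^{-s/2}$. These commutators $\zeta$ generate $Z$, and the claim follows.

For $\xi\neq0$, take $m=\lceil B|\xi|^{-2/s}\rceil$ with $B$ a large constant. The claim shows that $\|\mathsf P_U^mv\|_\infty\le\sqrt{1-\eta_0}\,\|v\|$ for every $v$. By (4), also $\operatorname{Lip}(\mathsf P_U^mv)/(4C_0)\le\|v\|/2$. Thus $\|\mathsf P_U^m\|\le\sqrt{1-\eta_0}$. All powers of $\mathsf P_U$ are uniformly bounded by (4), so iteration proves the lemma. ∎

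### 4.4. The upper bound

Fix Lipschitz $u$ and $w\in\mathcal W$, with $\hat w$ supported in $[-L,L]$. Define
$$J_n(x,\bar y,\eta)=n^{\bar Q/2}\,\mathbb E_x\Big[u(X_n)\,1_{\bar S_n=\bar\lambda}\,w(R_n-\tau)\,e^{i\eta\cdot z(S_n)/n^{s/2}}\Big].$$
Fourier inversion on $Z$ shows that the left side of (6) equals
$$(2\pi)^{-\kappa}\int_{n^{s/2}[-\pi,\pi]^\kappa}e^{-i\eta\cdot z(\lambda)/n^{s/2}}J_n(x,\bar y,\eta)\,d\eta.\tag{9}$$

**Lemma 10.** *On this domain, $|J_n(x,\bar y,\eta)|\le C\exp(-c|\eta|^{2/s})$, uniformly in $n,x,\bar y$.*

*Proof.* We may assume that $n$ is large. Put $\xi=\eta/n^{s/2}$. Let $\mathcal H$ consist of the functions $\Psi$ on $\Lambda\times\mathbb R$ such that:

* $\Psi(g\zeta)=e^{i\xi\cdot\zeta}\Psi(g)$ for $\zeta\in Z$;
* $|\Psi|\in L^2(\bar\Lambda\times\mathbb R)$;
* the Fourier transform of $\Psi$ in the real variable is supported in $[-L,L]$.

Right translation is a unitary representation $U$ on $\mathcal H$ to which Lemma 9 applies. The one-dimensional Sobolev inequality and the frequency restriction give
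$$\sum_{\bar\lambda'\in\bar\Lambda}\ \sum_{i\in\mathbb Z}\ \sup_{t\in[i,i+1]}|\Psi(\lambda',t)|^2\le C|\Psi|_{\mathcal H}^2.\tag{10}$$

Define $v_*:\Sigma\to\mathcal H$ by
$$v_*(x)(\lambda',t)=u(x)\,1_{\bar\lambda'=\bar\lambda}\,e^{i\xi\cdot z(\lambda')}\,w(t-\tau).$$
Then $J_n=n^{\bar Q/2}(\mathsf P_U^nv_*)(x)(e)$. We prove two smoothing estimates.

*First estimate.* On $\bar\Lambda\times\mathbb R$, the function $|(\mathsf P_U^nv_*)(x)|$ has bounded $L^1$ norm. Its supremum is $O(n^{-\bar Q/2})$, by (5) for the quotient. Its $L^2$ norm is therefore $O(n^{-\bar Q/4})$. Applying (4) over the last half of the steps controls the Lipschitz constant as well, so
$$\|\mathsf P_U^nv_*\|\le Cn^{-\bar Q/4}.$$

*Second estimate.* For every Lipschitz $v:\Sigma\to\mathcal H$,
$$|(\mathsf P_U^nv)(x)(e)|=\big|\mathbb E_x[v(X_n)(Y_n)]\big|\le Cn^{-\bar Q/4}\|v\| .$$
To prove this, fix a reference point of $\Sigma$ for each initial vertex, and put $J=\{1,\dots,\lfloor n/2\rfloor\}$. Let $X'$ be obtained by applying the letters after $J$ to the reference point of $o(X_{\max J})$. Then $X'$ is $\mathcal F_J$-measurable and $\mathbb E_x\operatorname{dist}(X_n,X')\le\vartheta^{n/2}$.

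By (10), replacing $v(X_n)$ by $v(X')$ costs $O(\vartheta^{n/2}\|v\|)$. By (7) for the quotient, together with (10),
$$\mathbb E_x|v(X')(Y_n)|^2\le Cn^{-\bar Q/2}\|v\|_\infty^2 .$$
Cauchy–Schwarz completes the second estimate.

Finally, split $\mathsf P_U^n$ into three nearly equal powers. Apply the first estimate, Lemma 9, and the second estimate, in that order. ∎

By Lemma 10, the integral (9) is bounded. Taking $u=1$ and $w\ge1_{[0,1]}$ proves (5) for $j=0$. Lemma 8 then proves it for every $j$.

### 4.5. Convergence

Fix $\eta$ and $0<\varepsilon<1/4$. Put $n'=n-\lfloor\varepsilon n\rfloor$ and $\varepsilon_1=\varepsilon^{1/(4s)}$. Consider the three events
$$|S_{n'}^{-1}S_n|>\varepsilon^{1/4}\sqrt n,\qquad|S_{\lfloor n/2\rfloor}|>\sqrt n/\varepsilon_1,\qquad|S_{\lfloor n/2\rfloor}^{-1}S_{n'}|>\sqrt n/\varepsilon_1 .$$
Each has probability $O(\varepsilon_1)$ by Lemma 6. Each depends only on letters outside an interval of length at least $\lfloor n/2\rfloor$. By (7) for the quotient, their contribution to $J_n$, with the integrand replaced by its absolute value, is $O(\varepsilon_1)$.

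The Baker–Campbell–Hausdorff formula gives
$$|z(gg')-z(g)|\le C|g'|(|g|+|g'|)^{s-1}.$$
Outside the three events, therefore, $|z(S_n)-z(S_{n'})|\le C\varepsilon_1n^{s/2}$. So replacing $z(S_n)$ by $z(S_{n'})$ in $J_n$ costs $O((1+|\eta|)\varepsilon_1)$.

After this replacement, condition on the first $n'$ steps and apply (6) for the quotient to the remaining steps. Then apply Lemma 6 to $Y_{n'}$. We obtain
$$\limsup_{n\to\infty}\ \sup_{x,\bar y}\Big|J_n(x,\bar y,\eta)-\nu(u)\Big(\int w\Big)I_\varepsilon(\delta_{1/\sqrt n}\bar y,\eta)\Big|\le C(1+|\eta|)\varepsilon_1,\tag{11}$$
where
$$I_\varepsilon(\bar g,\eta)=\mathbb E\Big[e^{i\eta\cdot z(W_{1-\varepsilon})}\,\varepsilon^{-\bar Q/2}\,\bar p\big(\delta_{1/\sqrt\varepsilon}(\bar W_{1-\varepsilon}^{-1}\bar g)\big)\Big].$$
The convergence supplied by Lemma 6 is uniform in $\bar g$. Indeed, $\bar p$ is continuous and vanishes at infinity, so these test functions of $W_{1-\varepsilon}$ form a bounded equicontinuous family.

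The functions $I_\varepsilon$ are continuous and do not depend on $u,w$. The rescaled points $\delta_{1/\sqrt n}\bar y$ become dense. Hence (11) shows that $I_\varepsilon$ is Cauchy as $\varepsilon\to0$, uniformly in $\bar g$ and locally uniformly in $\eta$.

Let $I$ be its limit. Then (11) holds with $I$ in place of $I_\varepsilon$ and with right side zero. Lemma 10 gives $|I(\bar g,\eta)|\le Ce^{-c|\eta|^{2/s}}$. Dominated convergence in (9) proves (6), with the continuous function
$$p(g)=(2\pi)^{-\kappa}\int e^{-i\eta\cdot z(g)}I(\bar g,\eta)\,d\eta .$$

By (5), $p$ decays rapidly. Summing (6) against a rescaled test function and comparing with Lemma 6 shows that $p$ is the density of $W_1$. Thus $W_t$ has density $p_t=t^{-Q/2}p\circ\delta_{1/\sqrt t}$.

It remains to prove positivity. The matrix $\mathsf C$ is positive definite and the first layer generates the Lie algebra. By the support theorem [SV] and Chow's theorem, $W_t$ has full support. So $p_{1/2}$ is positive on a dense open set, and $p=p_{1/2}*p_{1/2}$ is positive everywhere. This proves Theorem 7. ∎

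## 5. Descent

We first sum over the number of steps. For $u\in C(\Sigma)$ and $w\in C_c(\mathbb R)$, put
$$\mathcal G_T(x,\lambda)=\sum_{n\ge0}\mathbb E_x\big[u(X_n)1_{S_n=\lambda}\,w(T_n-T)\big],\qquad k(g)=\int_{\mathbb R}p_{1/\bar r}(g,\tau)\,d\tau .$$
The function $k$ is a heat kernel on $N$. It is continuous, positive and rapidly decaying.

**Lemma 11.** *As $T\to\infty$, uniformly in $x,\lambda$,*
$$T^{D/2}\mathcal G_T(x,\lambda)=\bar r^{-1}\nu(u)\Big(\int w\Big)k(\delta_{1/\sqrt T}\lambda)+o(1).$$
*Moreover, $T^{D/2}|\mathcal G_T(x,\lambda)|\le C_j(1+|\lambda|/\sqrt T)^{-j}$ for every $j$.*

*Proof.* Use Theorem 7 with $\tau=T-n\bar r$. The term $n=0$ vanishes for large $T$. If $n\bar r\notin[T/2,2T]$, then
$$|(\lambda,\tau)|/\sqrt n\ge c(|\lambda|+T+n)^{1/2}.$$
By (5), these terms sum to $O((|\lambda|+T)^{-j})$ for every $j$.

Each remaining term is at most
$$C_jT^{-Q/2}(1+|\lambda|/\sqrt T)^{-j}(1+|\tau|/\sqrt T)^{-2}.$$
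This gives the upper bound. It also shows that the terms with $|\tau|>B\sqrt T$ contribute $O(T^{-D/2}/B)$.

For $|\tau|\le B\sqrt T$, we have $n/T\to1/\bar r$, and (6) gives a Riemann sum in $\tau/\sqrt T$ of mesh $\bar r/\sqrt T$. Let $T\to\infty$, then $B\to\infty$. ∎

The next lemma is the counting principle of [Br1]. Its dense case is [Br1, Theorem 3.5]. Let $\iota:\Gamma\to G$ be as in Theorem 2, and put $\varrho=\iota\circ\rho$.

**Lemma 12.** *There is a connected closed subgroup $H_\infty\le N$, with a Haar measure $m_\infty$, such that for $A\in C_c(G)$ and $\Psi\in C_c(N)$,*
$$\lim_{t\to\infty}t^{d(G)-D}\sum_{\lambda\in\Lambda}A(\varrho(\lambda))\,\Psi(\delta_{1/t}\lambda)=\int_GA\ \int\Psi\,dm_\infty .$$

*Proof.* Let $H$ be a connected closed normal subgroup of $N$. By [Br1, §2.3 and Lemmas 2.16–2.17], the subgroups $\delta_{1/t}H$ converge to a connected subgroup $H_\infty$, and
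$$t^{d(N/H)-D}(\delta_{1/t})_*\mathrm{vol}_H\ \longrightarrow\ \text{a Haar measure on }H_\infty\tag{12}$$
vaguely.

Suppose first that $G=\Gamma$. By Malcev theory [Ra, Ch. II], $K$ is a cocompact lattice in its Zariski closure $H$. This subgroup is connected and normal, and $d(N/H)=d(\Gamma)$. Write $H=K\Omega$ with $\Omega$ a bounded fundamental domain of volume one.

For fixed $\lambda_0\in\Lambda$, both $\delta_{1/t}\lambda_0$ and $\delta_{1/t}\Omega$ tend to $e$. By uniform continuity and (12), the sum of $\Psi\circ\delta_{1/t}$ over $\lambda_0K$ differs from its integral over $H$ by $o(t^{D-d})$. This proves the discrete case.

In the dense case, $\varrho$ extends to a surjection $N\to G$ with connected kernel $H$, and $H\Lambda$ is dense in $N$. On the compact space $N/\Lambda$, consider
$$E_t(g)=t^{d(G)-D}\sum_\lambda A(\varrho(g\lambda))\Psi(\delta_{1/t}(g\lambda)).$$
By unfolding and (12), its integral tends to the asserted limit.

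Compare with the same integral for nonnegative test functions equal to one on much larger compact sets. This shows that the sum has $O(t^{D-d(G)})$ nonzero terms, uniformly in $g$. Uniform continuity of $A$ and $\Psi$ now shows that the $E_t$ are bounded and equicontinuous, and that $E_t(g'g)-E_t(g)\to0$ for $g'\in H$. Every subsequential limit is therefore $H$-invariant and continuous, hence constant. Evaluate at $g=e$. ∎

Define
$$c_G=\int_{H_\infty}k\,dm_\infty\in(0,\infty).\tag{13}$$

**Proposition 13.** *For $u\in C(\Sigma)$, $A\in C_c(G)$ and $w\in C_c(\mathbb R)$, uniformly in $x$,*
$$T^{d(G)/2}\sum_{n\ge0}\ \sum_{\sigma^ny=x}e^{f_n(y)}u(y)\,A(\iota\psi_n(y))\,w(r_n(y)-T)\ \longrightarrow\ c_G\,\frac{\nu(u)}{\nu(r)}\int A\int w .$$

*Proof.* After $n$ edge moves, the triple $(X,\rho(S),T)$ equals $(y,\psi_n(y)^{-1},r_n(y))$ with probability $e^{f_n(y)}$. Letters from $K$ leave this triple unchanged, and each value is held for a mean of two steps. The double sum is therefore
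$$\tfrac12\sum_\lambda A(\varrho(\lambda)^{-1})\,\mathcal G_T(x,\lambda).$$

By Lemma 12, the number of contributing $\lambda$ with $|\lambda|\le t$ is $O(t^{D-d(G)})$ for $t\ge1$. By Lemma 11 and a dyadic decomposition, the terms with $|\lambda|>B\sqrt T$ contribute $O(T^{-d(G)/2}/B)$.

For the remaining terms, insert the asymptotic of Lemma 11 and apply Lemma 12 to $k$ times a continuous cutoff. Let $T\to\infty$, then $B\to\infty$. Since $2\bar r=\nu(r)$ and $G$ is unimodular, the result follows. ∎

## 6. Proofs of the main results

### Theorem 1

We pass from preimages to periodic points as in Lalley [La]. We may assume $w\ge0$. Put
$$\mathcal Z_T=\sum_{n\ge1}\ \sum_{\sigma^nx=x}e^{f_n(x)}\,r(x)\,1_{\psi_n(x)=\alpha}\,w(r_n(x)-T).$$
Only $n\asymp T$ contribute.

Partition $\Sigma$ into cylinders $\mathcal C$ of length $j$, and choose $x_{\mathcal C}\in\mathcal C$. For $n\ge j$, the map
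$$x\mapsto y=x_0\cdots x_{n-1}x_{\mathcal C}$$
is a bijection from the fixed points of $\sigma^n$ in $\mathcal C$ onto $\mathcal C\cap\sigma^{-n}x_{\mathcal C}$. It preserves $\psi_n$, and changes $f_n$, $r_n$ and $r$ by $O(\theta^j)$.

Apply Proposition 13 with $G=\Gamma$, $A=1_{\{\alpha\}}$ and $u=r1_{\mathcal C}$. As time functions, use the upper and lower envelopes of $w$ under shifts of size $O(\theta^j)$. Summing over $\mathcal C$ and letting $j\to\infty$ gives
$$T^{d/2}\mathcal Z_T\to c_\Gamma\int w.$$

Two kinds of terms are exponentially small in $T$.

* *Points whose least period $m$ is smaller than $n$.* The Gibbs property gives $\sum_{\sigma^mx=x}e^{f_m(x)}\le C$ and $f_i\le C-\varepsilon i$ for some $\varepsilon>0$. Since $m\le n/2$, these points have total weight $O(ne^{-\varepsilon n/2})$.
* *Closed orbits in $M_0$ or $\Pi^{-1}M_0$.* Both flows are expansive, and their equilibrium states are unique and fully supported. The pressure on a proper closed invariant set is therefore less than $P$. This pressure bounds the growth rate of weighted sums over closed orbits in that set with period $T+O(1)$.

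The remaining prime orbits of the two flows correspond bijectively. Since $\alpha$ is central, the condition $\psi_n=\alpha$ is constant along a periodic shift orbit. The sum of $r$ along that orbit is $\ell(\gamma)$. Hence, for some $\varepsilon'>0$,
$$\mathcal Z_T=\sum_{\gamma\text{ prime},\ \Phi(\gamma)=\alpha}\ell(\gamma)\,e^{\int_\gamma(F-P)}w(\ell(\gamma)-T)+O(e^{-\varepsilon'T}).$$
As $\ell(\gamma)=T+O(1)$, the first assertion follows.

For $P>0$, approximate $w(\tau)=e^{P\tau}1_{[-B,0]}(\tau)$ from above and below by continuous functions. The first assertion also bounds the contribution of $\ell(\gamma)<T-B$ by
$$C\sum_{B-1\le i\le T}\frac{e^{P(T-i)}}{(1+T-i)^{1+d/2}}\le C'e^{-PB/2}\frac{e^{PT}}{T^{1+d/2}} .$$
Letting $B\to\infty$ proves the second assertion. ∎

### Theorem 2

The symbolic model of $M_G$ is the quotient of $\Sigma^\pm\times G\times\mathbb R$ by
$$\Theta(x,g,t)=(\sigma x,\ g\,\iota\psi(x_0),\ t-r(x)).$$
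Each $\Psi_i$ pulls back to $\sum_{n\in\mathbb Z}\widetilde\Psi_i\circ\Theta^n$ for some continuous compactly supported $\widetilde\Psi_i$. For large $T$, the correlation equals
$$\frac1{\nu(r)}\sum_{n\ge0}\int\widetilde\Psi_1(x,g,t)\,\widetilde\Psi_2\big(\sigma^nx,\ g\,\iota\psi_n(x),\ t+T-r_n(x)\big)\,d\nu\,dg\,dt .$$

Suppose first that $\widetilde\Psi_i=u_i(x)A_i(g)w_i(t)$, with $u_i\in C(\Sigma)$. Set
$$A(g')=\int A_1(g)A_2(gg')\,dg,\qquad w(\tau)=\int w_1(t)w_2(t-\tau)\,dt.$$
By duality for the Ruelle operator, the correlation is the double sum of Proposition 13, with $u=u_1$, integrated against $u_2\,d\nu/\nu(r)$. The proposition gives the required limit.

Finite sums of such products approximate uniformly every continuous compactly supported function that involves only the coordinates $x_i$ with $i\ge0$. The error is bounded by an arbitrarily small multiple of a fixed nonnegative product function. So the limit extends to these functions.

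If $\widetilde\Psi$ involves only coordinates $x_i$ with $i\ge-j$, replace it by $\widetilde\Psi\circ\Theta^j$. This has the same periodization and involves only nonnegative coordinates. A second uniform approximation of the same kind finishes the proof. ∎

### Corollary 3

(a) The theorem of Katsuda and Sunada [KS] gives (1) for $\Gamma^{ab}$. As noted in §1, this forces (N). Apply Theorem 1 with $F=0$.

(b) The geodesic flow is a weakly mixing Anosov flow. Suppose first that the deck group is nilpotent. The Bowen–Margulis and Liouville measures are equilibrium states of Hölder potentials. They are invariant under the flip $v\mapsto-v$, hence centred.

Reversing a closed geodesic preserves its length and inverts its holonomy. A pair $(t,\chi)$ violating (N) would therefore give $e^{2it\ell(\gamma)}=1$ for every $\gamma$, contrary to weak mixing. So both theorems apply.

In general, Gromov's theorem gives a normal nilpotent subgroup of finite index $j$ in the deck group, with the same growth degree. Let $V'$ be the corresponding finite cover of $V$. Each prime geodesic on $V$ with trivial holonomy has exactly $j$ lifts to $V'$, all prime, of the same length, and with trivial holonomy. Every other prime geodesic on $V'$ with trivial holonomy and length at most $T$ covers a geodesic of length at most $T/2$. There are $O(e^{hT/2})$ of these. Apply the nilpotent case to $V'$.

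(c) By [Sh] (see [DS, §2.3]), there is a closed form $\omega$, with class in $\Phi^*\operatorname{Hom}(\Gamma,\mathbb R)$, such that $F=\omega(\mathcal X)$ has a centred equilibrium state and pressure $h_*>0$. The weight $e^{\int_\gamma F}$ is constant on the orbits with holonomy $\alpha$. Apply Theorem 1. ∎

**Remark.** If $\Gamma$ has step two, the conjugacy class of any $\alpha$ is the coset $\alpha[\alpha,\Gamma]$. Applying Theorem 1 to $\Gamma/[\alpha,\Gamma]$ then gives the asymptotics for every conjugacy class, with $d$ replaced by $d(\Gamma/[\alpha,\Gamma])$.
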